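\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CX}{\mathcal X}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\NT}{\mathrm{NT}}
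\newcommand{\BB}{\mathrm{BB}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Northcott property for heights of cycles]{Northcott property for heights of cycles on\\ the product of a curve and a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a surface $S$ over $\Qb$ and a moving curve $C$, we prove that Beilinson--Bloch heights of transcendental cycles on $C\times S$ are Weil heights up to bounded functions. When $C$ moves in a linear system on $S$, the transcendental part of Zhang's arithmetic diagonal has height $(b_2-\rho)h(C)+O(1)$. For every surface with $p_g>0$, this gives the Northcott property on the whole linear system, the positivity predicted by Beilinson outside a set of bounded height, and a height bound for constant cycle curves.
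\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a surface and $C$ a curve over $\Qb$, both smooth, projective and connected, and let $X=C\times S$. In \cite{Zh}, S.~Zhang constructed the height pairing of Beilinson \cite{Be} and Bloch \cite{Bl} on homologically trivial cycles,
$$\pair{\cdot,\cdot}_\BB:\Ch^2(X)^0\times\Ch^2(X)^0\lra\BR .$$
He also modified the graph of a morphism $f:C\to S$ into such a cycle $\gamma$, the arithmetic diagonal. Beilinson's Hodge index conjecture predicts that $\pair{\gamma,\gamma}_\BB\ge 0$. Zhang computed this height over function fields when the reduction is good everywhere, and he expected a formula over number fields with Diophantine consequences. This paper determines such heights up to a bounded function when $S$ is fixed and $C$ moves. There are three theorems.

The first is about arithmetic diagonals. Let $b_2$ and $\rho$ be the second Betti number and the Picard number of $S$. Fix an ample class $\xi$, and let $\zeta_1,\dots,\zeta_{\rho-1}$ be real divisor classes with $\zeta_i\cdot\xi=0$ and $\zeta_i\cdot\zeta_j=-\delta_{ij}$. For an integral curve $C\subset S$, let $\gamma_C$ be the arithmetic diagonal of its normalization.

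\begin{thm}\label{thm-diag}
Let $L$ be a line bundle on $S$, and let $h$ be the Weil height on the projective space $|L|$. For all integral curves $C\in |L|(\Qb)$,
$$\pair{\gamma_C,\gamma_C}_\BB=(b_2-\rho)\,h(C)+\sum_i\pair{\gamma_C^*\zeta_i,\gamma_C^*\zeta_i}_\NT+O(1).$$
The implied constant depends neither on $C$ nor on its field of definition.
\end{thm}

No assumption is made on the reduction of $S$ or $C$, and no subvariety of $|L|$ is excluded. The N\'eron--Tate heights on the right are non-negative, and $b_2>\rho$ exactly when $p_g(S)>0$. Following Huybrechts \cite{Hu}, we call $C$ a constant cycle curve if all its complex points are rationally equivalent on $S_\BC$.

\begin{cor}\label{cor-north}
Assume that $p_g(S)>0$, and let $C$ run through the integral curves in $|L|(\Qb)$.
\begin{enumerate}
\item For any $H$ and $d$, only finitely many $C$ are defined over a number field of degree at most $d$ and have $\pair{\gamma_C,\gamma_C}_\BB\le H$.
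\item Outside a set of bounded height, $\pair{\gamma_C,\gamma_C}_\BB>0$. In particular, $\gamma_C$ has infinite order there.
\item The constant cycle curves form a set of bounded height.
\end{enumerate}
\end{cor}

The second theorem treats all transcendental cycles. Let $T\subset H^2(S)$ be the orthogonal complement of $\NS(S)$. Let $Y$ be any smooth projective variety over $\Qb$, and let $w\in\Ch^2(Y\times S)$ have cohomology class in $H^2(Y)\otimes T$. For a morphism $f:C\to Y$, the cycle $f^*w:=(f\times 1)^*w$ is homologically trivial. We define an additive function $\hat h_w$ on the one-cycles of $Y$ by
$$\hat h_w(f_*[C])=\pair{f^*w,f^*w}_\BB,\qquad f \text{ finite}.$$
Put $\kappa=p_{Y*}(w\cdot w)\in\Ch^2(Y)$.

\begin{thm}\label{thm-weil}
Let $B$ be a smooth projective variety over $\Qb$. Let $Z$ be an effective cycle of dimension $\dim B+1$ on $B\times Y$, all of whose fibers over $B$ have dimension one. Then $\CL=Z^*\kappa\in\Pic(B)_\BQ$ is nef, and
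$$\hat h_w(Z_b)=h_\CL(b)+O(1),\qquad b\in B(\Qb).$$
\end{thm}

The third theorem is a height inequality for arbitrary families of cycles. Let $\CC\to U$ be a smooth projective family of curves over a smooth quasi-projective variety over $\Qb$. Let $z\in\Ch^2(\CC\times S)$ have homologically trivial and bi-primitive fibers $z_b$ (see \S\ref{sec-tr}). Let $\nu$ be the $H^1\otimes T$-component of the normal function of $z$. Let $U^{\rm amp}\subset U(\BC)$ be the complement of the union of the analytic curves along which $\nu$ has constant Betti coordinates. It is Zariski open by \cite[Theorem 1.1]{GZ2}.

\begin{thm}\label{thm-ineq}
Let $h$ be a Weil height for an ample line bundle on a compactification of $U$.
\begin{enumerate}
\item For every $\epsilon>0$, the function $\pair{z_b,z_b}_\BB+\epsilon h(b)$ is bounded below on $U(\Qb)$.
\item For some $\epsilon>0$, the function $\pair{z_b,z_b}_\BB-\epsilon h(b)$ is bounded below on $U(\Qb)\cap U^{\rm amp}$.
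\end{enumerate}
\end{thm}

We do not prove Beilinson's conjecture itself. Our results do not give the sign of $\pair{\gamma_C,\gamma_C}_\BB$ for curves of small height, and our constants are not explicit.

The closest earlier work is that of Gao and Zhang \cite{GZ1}. They proved a height inequality and the Northcott property for Gross--Schoen and Ceresa cycles on an open subset of $\mathcal M_g$, and they conjectured such results for general families. They extended the geometric half of their proof in \cite{GZ2}. The arithmetic half rests on the formula of \cite{Zh10}, which expresses those heights through line bundles, and it is confined to those cycles. Theorem \ref{thm-weil} supplies the arithmetic half for $C\times S$ with $S$ fixed, where the cohomology of $S$ need not come from abelian varieties. It is an analogue in codimension two of Tate's theorem on elliptic surfaces \cite{Ta}. For archimedean local heights over a one-dimensional base, see Brosnan--Pearlstein \cite{BP} and Nakayama \cite{Na}.

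Over a base of higher dimension, the error term is in general unbounded even for N\'eron--Tate heights, because heights jump \cite{HdJ, BP}. There is no jump here because $T$ restricts to zero on every curve, however singular. This link between restrictions and singularities of normal functions is familiar from the program of Green and Griffiths; see \cite{BFNP}. The main difficulty is at the places where $S$ has bad reduction, since we need a real bound that holds over all ramified extensions at once. We compute the local height by $\ell$-adic monodromy and write it as a fixed $\BQ_\ell$-linear combination of bounded $\BQ$-valued functions. Zhang's theorem shows that the result is a rational number. A $\BQ$-linear projection $\BQ_\ell\to\BQ$ then gives the real bound.

The paper is arranged as follows. In \S2--3, we split off the transcendental part of a cycle and describe local pairings by monodromy. In \S4--6, we compare local pairings in a family with Weil functions, at good, archimedean and bad places in turn. In \S7--8, we prove the results stated above.

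Chow groups have rational coefficients, and heights are divided by the degree of the number field. The geometric fibers of families of curves are connected.

\section{Transcendental cycles}\label{sec-tr}

We view $z\in\Ch^2(X)$ as a correspondence, with maps $z_*$ from $C$ to $S$ and $z^*$ from $S$ to $C$. Let $\eta\in\Ch^1(C)$ have degree one. As in \cite[\S3]{Zh}, a cycle $z\in\Ch^2(X)^0$ is \emph{bi-primitive} if
$$z_*[C]=0,\qquad \AJ(z_*\eta)=0\ \text{ in }\Alb(S)_\BQ,\qquad z^*\xi=0 .$$
We call it \emph{transcendental} if moreover $z^*\zeta=0$ for all $\zeta\in\Ch^1(S)$. A cycle on a product is \emph{decomposable} if it is a sum of exterior products.

\begin{lem}\label{lem-orth}
Let $z$ be bi-primitive and $z'$ transcendental, and assume that $z-z'$ is decomposable. Then
$$\pair{z,z}_\BB=\pair{z',z'}_\BB+\sum_i\pair{z^*\zeta_i,z^*\zeta_i}_\NT .$$
\end{lem}

\begin{proof}
Since $\delta=z-z'$ is homologically trivial, we can write
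$$\delta=[C]\boxtimes u+\eta\boxtimes\beta+\sum_k\alpha_k\boxtimes d_k$$
with $\deg u=0$, $\beta\in\Pic^0(S)_\BQ$, $\alpha_k\in\Pic^0(C)_\BQ$ and $d_k\in\Ch^1(S)$. We use the projection formula and the comparison with N\'eron--Tate heights (\cite[\S5]{Zh}, \cite{Ku}). For any $y\in\Ch^2(X)^0$ they give
$$-\pair{y,\delta}_\BB=\pair{y_*[C],\AJ(u)}_\NT+\pair{\beta,\AJ(y_*\eta)}_\NT+\sum_k\pair{\alpha_k,y^*d_k}_\NT .$$
This vanishes for $y=z'$. The cycle $\delta$ is bi-primitive, and $\delta^*\zeta=\sum_k(d_k\cdot\zeta)\alpha_k$. Thus
$$\pair{\delta,\delta}_\BB=-\sum_{k,l}(d_k\cdot d_l)\pair{\alpha_k,\alpha_l}_\NT .$$
Now expand the intersection form in the basis $\xi,\zeta_i$, and use $\delta^*\xi=0$ and $\delta^*\zeta_i=z^*\zeta_i$.
\end{proof}

We need a version of the transcendental projector of Kahn, Murre and Pedrini \cite{KMP}. Write $\xi_1,\xi_2$ for the two pull-backs of $\xi$ to $S\times S$.

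\begin{lem}\label{lem-pi}
There are symmetric classes $\pi\in\Ch^2(S\times S)$ and $\mu\in\Ch^1(S\times S)$ such that:
\begin{enumerate}
\item $\pi$ acts on $H^*(S)$ as the projector onto $T$;
\item $\pi_*$ kills $\Ch^1(S)$ and maps $\Ch^2(S)$ to the Albanese kernel;
\item $\Delta_S-\pi-\mu\cdot(\xi_1+\xi_2)$ is decomposable.
\end{enumerate}
\end{lem}

\begin{proof}
Intersection with $\xi$ is an isogeny $\Pic^0(S)\to\Alb(S)$. Its inverse is given by a symmetric divisor class $\mu$ with cohomology class in $H^1\otimes H^1$. Then $\mu\xi_1$ and $\mu\xi_2$ act as the projectors onto $H^1$ and $H^3$. Let $o\in S$ be a point, and let $d_k$ and $d_k^\vee$ lift dual bases of $\NS(S)_\BQ$. The symmetric class
$$\pi'=\Delta_S-o\boxtimes[S]-[S]\boxtimes o-\mu\cdot(\xi_1+\xi_2)-\frac12\sum_k(d_k\boxtimes d_k^\vee+d_k^\vee\boxtimes d_k)$$
satisfies (1) and (3). By (1), it acts as zero on the Picard and Albanese varieties. Put
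$$\theta=\sum_kd_k^\vee\boxtimes\pi'_*d_k+[S]\boxtimes\pi'_*o .$$
This class is homologically trivial, and its transpose kills $\Ch^1(S)$ and $\Ch^2(S)$. So $\pi=\pi'-\theta-\theta^t$ has all three properties.
\end{proof}

For $w\in\Ch^2(Y\times S)$, put $w^\tr=(1\times\pi)_*w$. This operation commutes with pull-back in $Y$, and $w^\tr$ has class in $H^2(Y)\otimes T$.

\begin{lem}\label{lem-zero}
Let $w$ have class in $H^2(Y)\otimes T$. Let $C$ be a projective curve, possibly singular or reducible, over an algebraically closed extension of $\Qb$, and let $f:C\to Y$ be a morphism. Then the class of $w$ pulls back to zero in $H^4(C\times S)$.
\end{lem}

\begin{proof}
The pull-back lies in $H^2(C)\otimes T$. Its entry at a component $C_i$ is the class of the divisor $w_*f_*[C_i]$. This lies in both $T$ and $\NS(S)_\BQ$, so it is zero.
\end{proof}

By Lemmas \ref{lem-pi} and \ref{lem-zero}, the cycle $z^\tr$ is transcendental for every $z\in\Ch^2(X)$.

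Let $f:C\to S$ be birational onto its image, with graph $\Gamma$. Scale $\xi$ so that $\eta=f^*\xi$ has degree one. The arithmetic diagonal of \cite[\S6]{Zh} is the bi-primitive cycle
$$\gamma=\Gamma-[C]\boxtimes f_*\eta-\eta\boxtimes f_*[C]-\mu_f\cdot\xi ,$$
where $\mu_f$ is a suitable divisor class on $X$.

\begin{prop}\label{prop-dec}
For $z\in\Ch^2(X)^0$, the cycle $z-z^\tr$ is decomposable. So is $\gamma-f^*\pi$.
\end{prop}

\begin{proof}
Modulo decomposable cycles, Lemma \ref{lem-pi}(3) gives
$$z-z^\tr=(1\times\mu)_*(\xi\cdot z)+\xi\cdot(1\times\mu)_*z .$$
The first term is supported over finitely many points of $C$. In the second, the divisor $(1\times\mu)_*z$ is homologically trivial. So both terms are decomposable.

Since $f^*\pi=\Gamma^\tr$, the same computation gives $\gamma-f^*\pi=(f^*\mu-\mu_f)\cdot\xi$ modulo decomposable cycles. The left side is homologically trivial. By the hard Lefschetz theorem on $S$, the divisor $f^*\mu-\mu_f$ therefore has no component in $H^1(C)\otimes H^1(S)$. Hence it is decomposable.
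\end{proof}

\section{Local pairings}\label{sec-loc}

Suppose that $C$ and $S$ have strictly semistable models over the integers of a number field $K$. This property survives finite extensions of $K$ by \cite{Har}. Let $A_1,A_2$ be homologically trivial one-cycles on $X$ with disjoint supports. By \cite[Theorem 5.1]{Zh} and its proof, $X$ has a strictly semistable model $\CX$ with two properties:
\begin{enumerate}
\item the components of its geometric closed fibers satisfy the standard conjectures;
\item each $A_k$ has an extension $\bar A_k$ orthogonal to all vertical cycles.
\end{enumerate}
The height pairing is then
\begin{equation}\label{eq-sum}
\pair{A_1,A_2}_\BB=\frac1{[K:\BQ]}\sum_{p\le\infty}\ \sum_{\tau:K\to\Qb_p}\lambda_\tau .
\end{equation}
If $\tau$ induces a finite place $v$ with ramification index $e_v$ over $p$, then
$$\lambda_\tau=e_v^{-1}(\bar A_1\cdot\bar A_2)_v\log p,\qquad (\bar A_1\cdot\bar A_2)_v\in\BQ .$$
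If $p=\infty$, then $\lambda_\tau=\frac12\int_{A_2}g$, where $dd^cg+\delta_{A_1}=0$. We normalize $d^c$ by $dd^c\log|x|^2=\delta_0$.

We recall the $\ell$-adic description of the finite terms, due to Beilinson \cite[\S2]{Be} and Scholl \cite{Sch}; see also \cite[Appendix B]{LL}. Put $\Lambda=\BQ_\ell$ and $H=H^3(\bar X,\Lambda(2))$, where $\bar X$ is the geometric fiber. Take the group $H^3(\bar X\setminus|A_1|,|A_2|;\Lambda(2))$, pull it back along the class of $A_1$, and push it out along the trace on $A_2$. The result is a Galois module $M$ with a filtration
$$M_{-2}=\Lambda(1),\qquad M_{-1}/M_{-2}=H,\qquad M/M_{-1}=\Lambda .$$
The quotient $E=M/M_{-2}$ is the Abel--Jacobi extension of $A_1$. The submodule $M_{-1}$ is dual to the Abel--Jacobi extension of $A_2$.

\begin{lem}[Beilinson, Scholl]\label{lem-mono}
Let $R$ be a strictly henselian discrete valuation ring of characteristic zero in which $\ell$ is invertible, and let $t_\ell$ be its tame character. Let $\CX$ be regular, flat and projective over $R$ of relative dimension three. Let $\bar A_1,\bar A_2$ be cycles with class zero in $H^4(\CX,\Lambda(2))$ and with disjoint generic fibers. Then the extensions $E$ and $M_{-1}$ split. If $e\in M$ lifts $1\in\Lambda$ and has invariant image in $E$, then
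$$\sigma e-e=\pm(\bar A_1\cdot\bar A_2)\,t_\ell(\sigma)$$
for all $\sigma$ in the Galois group, with a universal sign.
\end{lem}

\begin{proof}
The class of $\bar A_1$ with supports is the boundary of some element $\alpha$ of $H^3(\CX\setminus|\bar A_1|,\Lambda(2))$. The image of $\alpha$ splits $E$. The same argument for $\bar A_2$ splits $M_{-1}$, so $\sigma e-e$ does not depend on the choice of $e$. Let $F$ be the fraction field of $R$. If $e$ lifts the image of $\alpha$, then $\sigma e-e$ is, up to sign, the trace of $\alpha\cup[\bar A_2]$ in $H^1(F,\Lambda(1))$. The boundary of $\alpha\cup[\bar A_2]$ is $[\bar A_1]\cup[\bar A_2]$. So this trace has valuation $\bar A_1\cdot\bar A_2$.
\end{proof}

We choose the identification $M_{-2}=\Lambda(1)$ so that the sign is $+$.

\begin{lem}\label{lem-flat}
Let $v\nmid\ell$ be a finite place of $K$. Zhang's extensions $\bar A_k$ satisfy the hypothesis of Lemma \ref{lem-mono} over the strict localization at $v$.
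\end{lem}

\begin{proof}
By proper base change, we may work on the geometric closed fiber. The restriction of $\bar A_k$ to each component is numerically trivial, hence homologically trivial by the standard conjectures. The kernel of restriction to the components has negative weights in $H^4(\CX_{\bar v},\Lambda(2))$. The class of $\bar A_k$ lies in this kernel and is fixed by Frobenius, so it is zero.
\end{proof}

In particular, any model and extensions as in Lemma \ref{lem-mono} compute $\lambda_\tau$.

\section{Families of curves}\label{sec-fam}

Let $Y$, $w$ and $\kappa$ be as in Theorem \ref{thm-weil}. The following proposition is proved in this section and the next two.

\begin{prop}\label{prop-key}
Let $B$ be a smooth projective variety over $\Qb$. Let $q:\CC\to B$ be a flat projective family of nodal curves with smooth generic fiber, and let $f:\CC\to Y$ be a morphism. Put $\CL=q_*f^*\kappa$. Then there is a dense open $U\subset B$ such that
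$$\pair{f_b^*w,f_b^*w}_\BB=h_\CL(b)+O(1),\qquad b\in U(\Qb).$$
The class $\CL$ is nef. It is big if the Betti coordinates of the normal function of $f^*w$ define an immersion at some point.
\end{prop}

The pairing for a general $S$ is defined in \cite[\S5]{Zh} by pulling back to an alteration with a strictly semistable model. This pull-back preserves the hypothesis on $w$, and it multiplies both the heights and $\kappa$ by the degree. So we may assume that $S$ has a strictly semistable model.

Let $\wt\CC\to\CC$ be a resolution that is an isomorphism over the smooth fibers. Let $\varphi:\wt\CC\times S\to Y\times S$ be the induced map. We also write $q$ for the projections of $\wt\CC$ and $\wt\CC\times S$ to $B$. Stratify the image of $\varphi$ by the dimension of the fibers. By the moving lemma, $w$ has a representative $w_1$ meeting all strata properly, so that $|A_1|:=\varphi^{-1}|w_1|$ has codimension two. In the same way, choose a second representative $w_2$ such that $|A_2|:=\varphi^{-1}|w_2|$ has codimension two and meets $|A_1|$ properly. Put
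$$A_k=\varphi^*w_k,\qquad D=q_*(A_1\cdot A_2).$$
Then $D$ is a $\BQ$-divisor on $B$ of class $\CL$.

Choose a dense open $U$ over which $\CC$ is smooth and the $|A_k|$ are flat and disjoint. We will shrink $U$ finitely many times. For a given $\ell$, we may thus assume that the modules $M$ of the fibers form a lisse sheaf on $U$.

Let $K$ be a number field over which all these objects are defined. For each $\tau:K\to\Qb_p$, the local pairing of $A_{1,b}$ and $A_{2,b}$ is a function $\lambda_\tau(b)$ on the algebraic points of $U(\Qb_p)$. By \eqref{eq-sum}, the height formula follows from two statements:
\begin{enumerate}
\item[(a)] for almost all $\tau$, the function $\lambda_\tau$ is the Weil function of $D$ given by a fixed integral model;
\item[(b)] for each $\tau$, after shrinking $U$, it differs from a Weil function of $D$ by a bounded function.
\end{enumerate}

We begin with (a). Fix $\ell$ and spread everything out over $\CO_K[1/n]$ with $\ell\mid n$. We may assume that $B$, $Y$ and $S$ have smooth projective models $\CB$, $\mathcal Y$ and $\CS$, that $\CC$ extends to a nodal curve over $\CB$, and that $f$ extends. The class of $w$ gives a section of the constructible sheaf on $\CB$ with stalks $H^4(\CC_b\times\CS_b,\Lambda(2))$. By Lemma \ref{lem-zero}, it vanishes at all points of characteristic zero. After enlarging $n$, it vanishes everywhere. We may also assume that the closed set of $\CB$ over which the preimages of $|w_1|$ and $|w_2|$ meet contains no vertical divisor. The push-forward to $\CB$ of the refined pull-back of $w_1\cdot w_2$ is then the closure $\bar D$ of $D$.

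\begin{lem}\label{lem-good}
Let $R$ be as in Lemma \ref{lem-mono}, and let $u:\Spec R\to\CB$ send the generic point to $U$. Then the cycles $A_k$ on the generic fiber have extensions as in Lemma \ref{lem-mono}, and
$$\bar A_1\cdot\bar A_2=\deg u^*\bar D .$$
If $R$ has residue characteristic zero, this holds for every prime $\ell$.
\end{lem}

\begin{proof}
Let $\CC'$ be the minimal resolution of $u^*\CC$. The scheme $\CX=\CC'\times_R\CS_R$ is regular because $\CS$ is smooth. Let $\bar A_k$ be the refined pull-back of $w_k$ to $\CX$. Its class vanishes on the closed fiber, hence on $\CX$. Refined Gysin maps commute with each other and with proper push-forward \cite[Chapters 6 and 20]{Fu}. Since $\CC$ is flat over $\CB$ and $\CC'\to u^*\CC$ is birational, the push-forward of $\bar A_1\cdot\bar A_2$ to $\Spec R$ is $u^*\bar D$.
\end{proof}

This proves (a).

\section{Archimedean places}\label{sec-arch}

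Fix $\tau:K\to\BC$. Choose closed real $(1,1)$-forms $\omega_i$ representing a basis of $T^{1,1}$, and a basis $\sigma_j$ of $H^0(S,\Omega^2_S)$, such that
$$\int_S\omega_i\wedge\omega_{i'}=-\delta_{ii'},\qquad \int_S\sigma_j\wedge\bar\sigma_{j'}=\delta_{jj'} .$$
The class of $w$ is represented by a form
$$\Omega=\sum_i\theta_i\boxtimes\omega_i+\sum_j(\sigma_j'\boxtimes\bar\sigma_j+\bar\sigma_j'\boxtimes\sigma_j).$$
Here the $\sigma_j'$ are holomorphic $2$-forms on $Y$, and the $\theta_i$ are closed real $(1,1)$-forms on $Y$. By Lemma \ref{lem-zero}, each $\theta_i$ has integral zero on every compact curve in $Y$.

Choose Green forms $G_k$ of logarithmic type with $dd^cG_k+\delta_{w_k}=\Omega$. Their pull-backs, written with the same letters, are Green forms for the $A_k$ \cite{GS}. For $b\in U(\BC)$, write $X_b=C_b\times S$ and solve $dd^c\phi_i=f_b^*\theta_i$ on $C_b$. Define
$$\psi(b)=\int_{A_{2,b}}G_1+\int_{X_b}\Omega\wedge G_2,\qquad \CE(b)=\sum_i\int_{C_b}d\phi_i\wedge d^c\phi_i .$$
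Shrink $U$ so that the resolutions on which the $G_k$ have logarithmic singularities have relative normal crossings over $U$. Then the $G_k$ restrict to Green forms on the fibers, and $\psi$ is continuous on $U(\BC)$.

\begin{prop}\label{prop-arch}
We have $2\lambda_\tau=\psi-\CE$. The function $\CE$ is bounded, and $\psi/2$ differs from a Weil function of $D$ by a bounded function.
\end{prop}

\begin{proof}
Put $\Phi=\sum_i\phi_i\omega_i$. On $X_b$ we have $dd^c\Phi=\Omega$, so we may compute $\lambda_\tau$ with $g=G_1-\Phi$. The equation for $G_2$ gives
$$\int_{A_{2,b}}\Phi=\int_{X_b}\Phi\wedge\Omega-\int_{X_b}\Omega\wedge G_2=\CE(b)-\int_{X_b}\Omega\wedge G_2 .$$
This proves the formula.

Let $b_0$ be any point of $B(\BC)$. Choose a neighborhood $V$ of $f(C_{b_0})$ in $Y(\BC)$ that deformation retracts onto $f(C_{b_0})$. The group $H_2(V)$ is generated by compact curves, so $\theta_i=d\beta_i$ on $V$. For $b\in U(\BC)$ near $b_0$, the curves $f(C_b)$ lie in a fixed compact subset of $V$. The form $f_b^*\beta_i-d^c\phi_i$ is closed, and $d^c\phi_i$ is orthogonal to closed forms. Let $\omega$ be a positive curvature form of an ample line bundle on $Y$. We obtain
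$$\|d^c\phi_i\|^2_{L^2}\le\|f_b^*\beta_i\|^2_{L^2}\le c\int_{C_b}f_b^*\omega ,$$
with $c$ independent of $b$. The last integral is constant. Since $B(\BC)$ is compact, $\CE$ is bounded.

The function $\psi$ is the push-forward of the star product $G_1*G_2$. So, as currents on $B$,
$$dd^c\psi+\delta_D=q_*f^*\Theta,\qquad \Theta=\int_S\Omega^2 .$$
It remains to show that $q_*f^*\Theta$ has locally bounded potentials. For large $c$, both currents $q_*f^*(c\omega^2\pm\Theta)$ are closed and positive. Their local plurisubharmonic potentials are locally bounded above. The sum of these potentials is locally bounded, because $q_*f^*\omega^2$ is the curvature of a Deligne pairing, whose metric is continuous \cite{Mo}. So each of the two is locally bounded, and so is their difference.
\end{proof}

This proves (b) for archimedean $\tau$. It also gives the last two assertions of Proposition \ref{prop-key}, as follows. Choose the $\phi_i$ to vary smoothly with $b$, and put $\theta_i'=f^*\theta_i-dd^c\phi_i$ on the total space over $U$. Then
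$$2\,dd^c\lambda_\tau=q_*(\Omega-dd^c\Phi)^2=-\sum_iq_*(\theta_i'^{\,2})+2\sum_jq_*f^*(\sigma_j'\wedge\bar\sigma_j')\quad\text{on }U .$$
The form $\theta_i'$ vanishes along the fibers, so $\theta_i'^{\,2}\le0$ over any curve in $U$. Thus $\lambda_\tau$ defines a metric on $\CL$ with semipositive curvature on $U$. By Proposition \ref{prop-arch}, it extends to a bounded plurisubharmonic metric on $B$. Hence $\CL$ is nef \cite{De}, and it is big if the curvature is positive definite at some point \cite{Bo}. By Hain's formula, this curvature is a positive multiple of the Betti form of the normal function, whose kernel is the kernel of the derivative of the Betti coordinates \cite{Ha1, Ha2, GZ1}.

\section{Bad places}\label{sec-bad}

We now prove (b) for an arbitrary embedding $\tau:K\to\Qb_p$ with $p<\infty$. Fix $\ell\ne p$. We need a classical fact. For graphs, it is Kirchhoff's bound for the currents in an electrical network.

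\begin{lem}\label{lem-kir}
Let $Q_1,\dots,Q_r$ be positive semidefinite real matrices with positive definite sum. For $a\in\BR_{>0}^r$, put $Q(a)=\sum a_iQ_i$. Then the matrices $R_i(a)=Q(a)^{-1}a_iQ_i$ are bounded independently of $a$.
\end{lem}

\begin{proof}
Write each $Q_i$ as a sum of matrices $v_\epsilon v_\epsilon^t$. Then $Q(a)=\sum_\epsilon l_\epsilon v_\epsilon v_\epsilon^t$, where each $l_\epsilon$ is one of the $a_i$. It suffices to bound $Q(a)^{-1}l_\epsilon v_\epsilon$. Let $P$ run through the sets of indices for which $v_P=(v_\epsilon)_{\epsilon\in P}$ is a basis, and let $(v^\vee_{\epsilon,P})$ be the dual basis. Apply the Cauchy--Binet formula to $\det(Q(a)+l_\epsilon v_\epsilon y^t)$ and compare the terms linear in $y$. This gives
$$Q(a)^{-1}l_\epsilon v_\epsilon=\sum_{P\ni\epsilon}m_P\,v^\vee_{\epsilon,P},\qquad m_P=\frac{\det(v_P)^2\prod_{\epsilon'\in P}l_{\epsilon'}}{\det Q(a)} .$$
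The $m_P$ are positive, and their sum over all $P$ is $1$.
\end{proof}

\subsection*{A model of the base}
We use de Jong's alteration theorem for pairs and the properness of the moduli of stable pointed curves \cite[2.24 and Theorem 6.5]{dJ}. They give a finite extension $F$ of $\BQ_p$ containing $\tau(K)$, a projective strictly semistable pair $(\CB',\cD)$ over $\CO_F$, and an alteration $\CB'_F\to B_F$, such that:
\begin{enumerate}
\item $U'=\CB'\setminus\cD$ maps to $U$;
\item a lattice in the sheaf $M$ becomes trivial modulo $\ell^2$ on $U'$;
\item the curve over $U'$ extends to a nodal curve over $\CB'$.
\end{enumerate}
Here $\cD=\bigcup\cD_i$ is a divisor with strict normal crossings that contains the special fiber, which is reduced. The intersections of its horizontal components are flat over $\CO_F$. After shrinking $U$, it suffices to treat the points of $U'(\Qb_p)$ that lie over algebraic points of $U$. We call these points algebraic. They are $p$-adically dense.

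Let $x$ be a geometric point of $\CB'$. Restrict $M$ to the complement of $\cD$ in the strict localization at $x$. By (2), Abhyankar's lemma and the monodromy theorem, this restriction is a filtered vector space $M_x$ with commuting nilpotent operators $N_i$, one for each $\cD_i$ through $x$. (We trivialize Tate twists when writing these operators.) If $x'$ specializes to $x$, then $M_{x'}$ is obtained from $M_x$ by forgetting the $N_i$ with $x'\notin\cD_i$. So the isomorphism class of $(M_x,(N_i))$ is constant on each of the finitely many strata of $\cD$.

Fix a closed point $x$ of the special fiber, and drop $x$ from the notation $M_x$. Let $I$ and $J$ index the vertical and the horizontal components through $x$. Put
$$\CA=\Big\{a\in\BQ_{>0}^{I\cup J}:\ \sum_{i\in I}a_i=1\Big\},\qquad N(a)=\sum_{i\in I\cup J}a_iN_i .$$
Let $\varpi$ be a uniformizer of $F$, and give it valuation $1$. Let $u$ be an algebraic point that reduces to the stratum of $x$. The valuations at $u$ of local equations of the $\cD_i$ form a vector $a\in\CA$. By Lemmas \ref{lem-mono} and \ref{lem-flat},
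\begin{equation}\label{eq-lam}
\frac{\lambda_\tau(u)}{-\log|\varpi|}=N(a)e\in\BQ
\end{equation}
for every lift $e\in M$ of $1$ such that $N(a)e\in M_{-2}$. Let $c_j$ be the multiplicity of $\cD_j$ in the pull-back of $D$. In the same normalization, $\sum_{j\in J}c_ja_j$ is the value at $u$ of a Weil function of $D$.

Call a function from $\CA$ to a $\Lambda$-vector space \emph{rationally bounded} if it is a finite sum $\sum_k r_k(a)m_k$, where the $m_k$ are fixed vectors and the $r_k:\CA\to\BQ$ are bounded for the real absolute value.

\begin{prop}\label{prop-bad}
For each $a\in\CA$ there is a lift $e(a)\in M$ of $1$ with $N(a)e(a)\in M_{-2}$, such that
$$N(a)e(a)-\sum_{j\in J}c_ja_j$$
is a rationally bounded function of $a$.
\end{prop}

This implies (b). Indeed, choose a $\BQ$-linear map $\Lambda\to\BQ$ that is the identity on $\BQ$. It takes a rationally bounded function to a bounded one. By \eqref{eq-lam}, it does not change the value of the function in Proposition \ref{prop-bad} when $a$ comes from an algebraic point $u$. So these values are bounded on each stratum.

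\begin{proof}[Proof of Proposition \ref{prop-bad}]
A Frobenius element at a point reducing to $x$ grades $M$, $H^*(C)$ and $H^*(S)$ by weights. Each $N_i$ has degree $-2$. On $H^*(S)$, the operator $N_j$ is zero for $j\in J$. For $i\in I$, the operator $N_i$ on $H^*(S)$ is the monodromy operator $N_S$ of $S$ over $F$, because the special fiber of $\CB'$ is reduced.

\smallskip\noindent\emph{Step 1: horizontal components.}
Let $x'$ be the generic point of the component of $\bigcap_{j\in J}\cD_j$ through $x$. It has characteristic zero, so it maps to $B$. By Lemma \ref{lem-zero} and proper base change, the class of $w$ vanishes on the pull-back of $\CC\times S$ to the strict localization at $x'$. As in the proof of Lemma \ref{lem-mono}, the extensions $E$ and $M_{-1}$ therefore split over the complement of $\cD$ in this localization. Thus there are a lift $e_0\in M$ of $1$ and a retraction $\phi:M_{-1}\to M_{-2}$ such that
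\begin{equation}\label{eq-hor}
N_je_0\in M_{-2},\qquad \phi(N_jM_{-1})=0\qquad\text{for all }j\in J .
\end{equation}
We replace $e_0$ by its component of weight zero. Lemmas \ref{lem-mono} and \ref{lem-good}, applied at the generic point of $\cD_j$, give $N_je_0=c_j$.

\smallskip\noindent\emph{Step 2: vertical components.}
For $i\in I$, let $n_i\in H$ be the image of $N_ie_0$. It has weight $-2$. Since the operators commute,
\begin{equation}\label{eq-comm}
N_jn_i=0\qquad(j\in J).
\end{equation}
Choose an algebraic point whose reduction lies on $\cD_i$ and on no other component. By Lemmas \ref{lem-mono} and \ref{lem-flat} at that point, $E$ splits under the single operator $N_i$. This property is constant along $\cD_i$. Hence
\begin{equation}\label{eq-vert}
n_i=N_iy_i\qquad\text{for some $y_i\in H$ of weight zero.}
\end{equation}

\smallskip\noindent\emph{Step 3: a bounded solution.}
Put $n(a)=\sum_{i\in I}a_in_i$. We construct a rationally bounded $y(a)\in H$ with
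\begin{equation}\label{eq-solve}
N(a)y(a)=-n(a).
\end{equation}
We treat the three K\"unneth summands of $H$ separately. On $H^0(C)\otimes H^3(S)$ and $H^2(C)\otimes H^1(S)$, we have $N(a)=N_S=N_i$ for all $i\in I$. There we take $y(a)=-\sum_{i\in I}a_iy_i$.

The remaining summand is $\Hom(H^2(S),H^1(C))$. The weight-monodromy theorem for surfaces \cite{RZ} says that $H^2(S)$ has a basis made of strings
$$s_0,\quad s_1=N_Ss_0,\quad\dots,\quad s_m=N_S^ms_0,\qquad s_{m+1}:=N_Ss_m=0,$$
where $m\in\{0,1,2\}$ and $s_k$ has weight $2+m-2k$. On such a string, equation \eqref{eq-solve} for $y=y(a)$ reads
\begin{equation}\label{eq-rec}
y(s_{k+1})=N(a)\big(y(s_k)\big)+n(a)(s_k),\qquad 0\le k\le m .
\end{equation}

Suppose that $m\ge1$. Put $y(s_0)=0$, and define $y(s_1),\dots,y(s_m)$ by \eqref{eq-rec}. The equation for $k=m$ then holds, because its right side has weight $-m$ and $H^1(C)$ has no negative weights. By \eqref{eq-comm}, the $N_j$ with $j\in J$ kill the image of $n(a)$. So the $y(s_k)$ are polynomials in the variables $a_i$ with $i\in I$. These variables lie in $(0,1]$, so the $y(s_k)$ are rationally bounded.

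Suppose that $m=0$. By \eqref{eq-vert}, the equation is
$$N(a)\big(y(s_0)\big)=-\sum_{i\in I}a_iN_i\big(y_i(s_0)\big),$$
where the $y_i(s_0)$ have weight two. Let $G$ be the dual graph of the nodal curve over $x$. The parts of $H^1(C)$ of weights two and zero are $H_1(G,\Lambda)$ and $H^1(G,\Lambda)$. By the Picard--Lefschetz formula \cite[Expos\'e IX]{SGA7}, up to a common sign, $N_i$ is given on $H_1(G,\Lambda)$ by the integral quadratic form
$$Q_i=\sum_{\epsilon}m_{i\epsilon}\,(\epsilon^*)^2,\qquad i\in I\cup J .$$
Here $\epsilon$ runs through the edges, $\epsilon^*$ is the coefficient of $\epsilon$ in a cycle, and $m_{i\epsilon}\ge0$ is the order along $\cD_i$ of the smoothing parameter of the node. Each edge has some $m_{i\epsilon}>0$, so $\sum Q_i$ is positive definite. We take
$$y(s_0)=-\sum_{i\in I}R_i(a)\,y_i(s_0).$$
The matrices $R_i(a)$ are rational, and they are bounded by Lemma \ref{lem-kir}. So $y(s_0)$ is rationally bounded.

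\smallskip\noindent\emph{Step 4: conclusion.}
Lift $y(a)$ to $\tilde y(a)\in M_{-1}$ by a fixed linear section, and put $e(a)=e_0+\tilde y(a)$. By \eqref{eq-solve}, we have $N(a)e(a)\in M_{-2}$. Applying $\phi$ and using \eqref{eq-hor}, we get
$$N(a)e(a)=\sum_{j\in J}c_ja_j+\sum_{i\in I}a_i\,\phi\big(N_ie(a)\big).$$
The last sum is rationally bounded.
\end{proof}

The proof of Proposition \ref{prop-key} is now complete.

\section{Global heights}

\begin{proof}[Proof of Theorem \ref{thm-weil}]
By noetherian induction, it suffices to prove the formula on a dense open subset of each irreducible closed subvariety $V\subset B$. Let $B_1\to V$ be an alteration with $B_1$ smooth and projective, and let $Z_1$ be the pull-back of $Z$ to $B_1\times Y$. Since $Z$ has fibers of dimension one, $Z_1$ is an effective cycle whose components dominate $B_1$. Its fibers are those of $Z$, and $Z_1^*\kappa$ is the pull-back of $\CL$.

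We may choose $B_1$ so that the components of the generic fiber of $Z_1$ are geometrically integral. By the properness of the moduli of stable maps, we may also assume that their normalizations extend to nodal curves $q_k:\CC_k\to B_1$ with morphisms $f_k:\CC_k\to Y$. Then, for some $m_k>0$,
$$Z_1=\sum_km_k\,(q_k,f_k)_*[\CC_k],\qquad Z_1^*\kappa=\sum_km_k\,q_{k*}f_k^*\kappa .$$
Apply Proposition \ref{prop-key} to each $\CC_k$ and add the results. This gives the formula on a dense open subset of $B_1$, whose image contains a dense open subset of $V$. The case $V=B$ also shows that $\CL$ is nef.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ineq}]
Let $Y$ be a smooth projective compactification of $\CC$. Extend $z$ to $Y\times S$, and put $w=z^\tr$. The restriction of $w$ to $C_b\times S$ is $z_b^\tr$, and its normal function is $\nu$. By Lemma \ref{lem-orth} and Proposition \ref{prop-dec},
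$$\pair{z_b,z_b}_\BB\ge\pair{z_b^\tr,z_b^\tr}_\BB .$$

Let $V\subset U$ be an irreducible closed subvariety over $\Qb$. As above, choose a smooth projective alteration $B$ of its closure, over which the maps $C_b\to Y$ extend to a family of nodal curves. The pull-back of $h$ is a height for a big and nef class $\mathcal H$ on $B$. Let $\CL$ be the nef class given by Proposition \ref{prop-key}. For $\epsilon>0$, the class $\CL+\epsilon\mathcal H$ is big, so its height is bounded below on a dense open subset. Noetherian induction gives (1).

Suppose that $V$ meets $U^{\rm amp}$. Then a dense open subset of $V(\BC)$ contains no analytic curve along which $\nu$ has constant Betti coordinates. By \cite[\S1.2]{GZ2}, these coordinates define an immersion at some point of $V$. So $\CL$ is big, and so is $\CL-\epsilon\mathcal H$ for small $\epsilon>0$. Its height is bounded below on a dense open subset. Noetherian induction on the subvarieties meeting $U^{\rm amp}$ gives (2).
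\end{proof}

\section{Arithmetic diagonals}

\begin{proof}[Proof of Theorem \ref{thm-diag}]
Apply Theorem \ref{thm-weil} with $Y=S$, $w=\pi$, $B=|L|$, and $Z$ the universal divisor. The class of $\pi$ is $\sum x_i\otimes x_i^\vee$ for dual bases of $T$. So $\kappa$ is a zero-cycle of degree
$$\pi\cdot\pi=\dim T=b_2-\rho .$$
The divisor $Z$ has class $\CO(1)\boxtimes L$. Hence $Z^*\kappa=\CO(b_2-\rho)$, and
\begin{equation}\label{eq-main}
\hat h_\pi(C)=(b_2-\rho)\,h(C)+O(1),\qquad C\in|L|(\Qb).
\end{equation}
Let $C$ be integral, with normalization $f$. By Proposition \ref{prop-dec}, Lemma \ref{lem-orth} applies to $z=\gamma_C$ and $z'=f^*\pi$. It gives
$$\pair{\gamma_C,\gamma_C}_\BB=\hat h_\pi(C)+\sum_i\pair{\gamma_C^*\zeta_i,\gamma_C^*\zeta_i}_\NT .\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-north}]
We have $b_2-\rho\ge2p_g>0$. Parts (1) and (2) follow from Theorem \ref{thm-diag} and Northcott's theorem on $|L|$.

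Let $C$ be a constant cycle curve. By the argument of Bloch and Srinivas \cite{BS}, the graph $\Gamma$ of its normalization is the sum of a constant section and a cycle supported over finitely many points of the curve. So $\Gamma$ is decomposable, and so is $\Gamma^\tr=f^*\pi$. Lemma \ref{lem-orth} with $z=0$ and $z'=f^*\pi$ gives $\hat h_\pi(C)=0$. Now \eqref{eq-main} bounds $h(C)$.
\end{proof}

The assumption $p_g>0$ cannot be dropped: on $\BP^2$ the arithmetic diagonals of smooth curves vanish \cite[\S6]{Zh}, and every curve is a constant cycle curve.

\begin{example}
Let $S$ be a K3 surface of Picard number one over $\Qb$. The N\'eron--Tate terms are absent, so in every linear system
$$\pair{\gamma_C,\gamma_C}_\BB=21\,h(C)+O(1).$$
Over a function field with good reduction, the non-negativity of the left side is the inequality for $\omega_{\CC}^2$ conjectured in \cite[\S7]{Zh}. Over a number field, we find that the left side is positive for all but finitely many integral curves in $|L|$.

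For any K3 surface, Huybrechts \cite{Hu} proved that a linear system contains only finitely many constant cycle curves of bounded order. Corollary \ref{cor-north} gives finiteness for all orders together, over number fields of bounded degree.
\end{example}

\begin{thebibliography}{BFNP}

\bibitem[Be]{Be} A. Beilinson, {\em Height pairing between algebraic cycles.} In: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer (1987), 1--25.

\bibitem[Bl]{Bl} S. Bloch, {\em Height pairings for algebraic cycles.} J. Pure Appl. Algebra 34 (1984), 119--145.

\bibitem[BS]{BS} S. Bloch and V. Srinivas, {\em Remarks on correspondences and algebraic cycles.} Amer. J. Math. 105 (1983), 1235--1253.

\bibitem[Bo]{Bo} S. Boucksom, {\em On the volume of a line bundle.} Internat. J. Math. 13 (2002), 1043--1063.

\bibitem[BFNP]{BFNP} P. Brosnan, H. Fang, Z. Nie, and G. Pearlstein, {\em Singularities of admissible normal functions.} Invent. Math. 177 (2009), 599--629.

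\bibitem[BP]{BP} P. Brosnan and G. Pearlstein, {\em Jumps in the Archimedean height.} Duke Math. J. 168 (2019), 1737--1842.

\bibitem[dJ]{dJ} A. J. de Jong, {\em Smoothness, semi-stability and alterations.} Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem[De]{De} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory.} J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[Fu]{Fu} W. Fulton, {\em Intersection theory.} Springer, 1984.

\bibitem[GZ1]{GZ1} Z. Gao and S. Zhang, {\em Heights of Ceresa and Gross--Schoen cycles.} arXiv:2407.01304.

\bibitem[GZ2]{GZ2} Z. Gao and S. Zhang, {\em Rank of normal functions and Betti strata.} arXiv:2601.11805.

\bibitem[GS]{GS} H. Gillet and C. Soul\'e, {\em Arithmetic intersection theory.} Publ. Math. IH\'ES 72 (1990), 93--174.

\bibitem[SGA7]{SGA7} A. Grothendieck, {\em Groupes de monodromie en g\'eom\'etrie alg\'ebrique I.} Lecture Notes in Math. 288, Springer, 1972.

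\bibitem[Ha1]{Ha1} R. Hain, {\em Biextensions and heights associated to curves of odd genus.} Duke Math. J. 61 (1990), 859--898.

\bibitem[Ha2]{Ha2} R. Hain, {\em Normal functions and the geometry of moduli spaces of curves.} In: Handbook of moduli, Vol. I, International Press (2013), 527--578.

\bibitem[Har]{Har} U. Hartl, {\em Semi-stability and base change.} Arch. Math. 77 (2001), 215--221.

\bibitem[HdJ]{HdJ} D. Holmes and R. de Jong, {\em Asymptotics of the N\'eron height pairing.} Math. Res. Lett. 22 (2015), 1337--1371.

\bibitem[Hu]{Hu} D. Huybrechts, {\em Curves and cycles on K3 surfaces,} with an appendix by C. Voisin. Algebr. Geom. 1 (2014), 69--106.

\bibitem[KMP]{KMP} B. Kahn, J. Murre, and C. Pedrini, {\em On the transcendental part of the motive of a surface.} In: Algebraic cycles and motives, Vol. 2, Cambridge Univ. Press (2007), 143--202.

\bibitem[Ku]{Ku} K. K\"unnemann, {\em Higher Picard varieties and the height pairing.} Amer. J. Math. 118 (1996), 781--797.

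\bibitem[LL]{LL} C. Li and Y. Liu, {\em Chow groups and $L$-derivatives of automorphic motives for unitary groups.} Ann. of Math. 194 (2021), 817--901.

\bibitem[Mo]{Mo} A. Moriwaki, {\em The continuity of Deligne's pairing.} Internat. Math. Res. Notices (1999), no. 19, 1057--1066.

\bibitem[Na]{Na} Y. Nakayama, {\em Asymptotics of local height pairing without Hodge conjecture.} arXiv:2610.30574.

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, {\em \"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik.} Invent. Math. 68 (1982), 21--101.

\bibitem[Sch]{Sch} A. J. Scholl, {\em Height pairings and special values of $L$-functions.} In: Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994), 571--598.

\bibitem[Ta]{Ta} J. Tate, {\em Variation of the canonical height of a point depending on a parameter.} Amer. J. Math. 105 (1983), 287--294.

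\bibitem[Zh10]{Zh10} S. Zhang, {\em Gross--Schoen cycles and dualising sheaves.} Invent. Math. 179 (2010), 1--73.

\bibitem[Zh]{Zh} S. Zhang, {\em Height pairings for algebraic cycles on the product of a curve and a surface.} arXiv preprint, 2021.

\end{thebibliography}
\end{document}
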